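\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\setlist[itemize]{leftmargin=6mm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ck}{\mathfrak C}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Neg}{Neg}
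\DeclareMathOperator{\Att}{Att}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Co-context-free groups \\ beyond Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove Lehnert's conjecture: there is a finitely generated group with context-free co-word problem which does not embed in Thompson's group $V$, or equivalently which has no faithful context-free action. Two further results show how the conjecture fails.
\begin{itemize}
\item The counterexample is the quotient of a subgroup of $V$ by a central subgroup of order $2$.
\item No other group can take the place of $V$: no co-context-free group contains all co-context-free groups.
\end{itemize}
\end{abstract}

By the theorem of Muller and Schupp \cite{MS}, a group has context-free word problem exactly when it is virtually free. Asking instead that the \emph{complement} of the word problem be context-free gives a much larger class of finitely generated groups, the \emph{co-context-free} groups of Holt, Rees, R\"over and Thomas \cite{HRRT}. Lehnert and Schweitzer showed that it contains all finitely generated subgroups of Thompson's group $V$ \cite{LS}. Lehnert predicted that one group of quasi-automorphisms of a tree contains every co-context-free group \cite{Lehnert}, and Bleak, Matucci and Neunh\"offer embedded that group in $V$ \cite{BMN}. The prediction thus became:

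\textbf{Conjecture (Lehnert).} Every co-context-free group embeds in $V$.

Recently, Bodart, D'Angeli, Perego and Rodaro \cite{BDPR}, and independently Jaspars \cite{Jaspars}, identified the finitely generated subgroups of $V$. They are the groups with a faithful context-free action, that is, the \textbf{CF-TR} groups of \cite{CFTR}. The paper \cite{BDPR} also embeds in $V$ the potential counterexamples of \cite{BZ,Farley}, and with them all groups then known to be co-context-free. New obstructions to embedding in $V$ appear in \cite{BDPR,HSZ}, but none of the groups they exclude is known to be co-context-free.

\bigskip

Our first result is that the characterisation of \cite{BDPR,Jaspars} does not extend to co-context-free groups.

\begin{mainthm}\label{thm:A}
There is a co-context-free group $G$ which does not embed in $V$, and hence is not \textbf{CF-TR}. More precisely,
\begin{itemize}
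\item $G$ contains an involution which is killed by every homomorphism $G\to V$,
\item $G$ has an elementary abelian normal $2$-subgroup whose quotient embeds in $V$, and
\item $G$ is the quotient of a finitely generated subgroup of $V$ by a central subgroup of order~$2$.
\end{itemize}
\end{mainthm}

One might hope to repair the conjecture by enlarging $V$, or by generalising context-free graphs to some other effective family of finite descriptions. Our second result rules out both options.

\begin{mainthm}\label{thm:B}
No co-context-free group contains all co-context-free groups. More generally, let $U_1,U_2,\ldots$ be co-context-free groups such that a grammar for the co-word problem of $U_i$ can be computed from $i$. Then some co-context-free group embeds in none of the $U_i$.
\end{mainthm}

Both theorems exploit the fact that the guesses of a non-deterministic automaton need not come from a group action, as long as wrong guesses are harmless. Call an element $z$ of a finitely generated group $L$ \emph{detectable} if some context-free language contains all words representing $z$ and no word representing $1$. In Section \ref{sec:detect}, we use harmless guesses to construct a detectable central involution which is killed by every homomorphism to $V$.

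The group $L$ obtained there is far from co-context-free, so we need to move $z$ into a better group. In Section \ref{sec:neg}, we attach to an involution $\zeta\in G$ a normal subgroup $\Neg_G(\zeta)$ of its centraliser, generated by the \emph{negligible} elements. In $V$, these act trivially on the support of $\zeta$. In a co-context-free group, no product of them equals $\zeta$. Sections \ref{sec:weights} and \ref{sec:groups} then prove the following transfer result.

\begin{mainthm}\label{thm:C}
Let $L$ be a finitely presented group and $z\in L$ a detectable central involution. There exist a co-context-free group $G$, an involution $\zeta\in G$, and a homomorphism
\[ L\longrightarrow C_G(\zeta)/\Neg_G(\zeta) \]
sending $z$ to the class of $\zeta$. Moreover, $G$ has the last two properties listed in Theorem \ref{thm:A}.
\end{mainthm}

Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:end}. Our examples have torsion, and we do not know whether the conjecture holds for torsion-free groups, or for finitely presented groups.

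\section{Background}

Groups act on the right. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$, and $\supp(g)$ is the set of points moved by $g$. The set $\N$ contains $0$.

\subsection{Thompson's group \texorpdfstring{$V$}{V}}

The elements of $V$ are the homeomorphisms of $\Ck=\{0,1\}^\infty$ which are locally prefix replacements $u\eta\mapsto u'\eta$. If $g\in V$ fixes $\xi$ and has this form near $\xi$, put $\varepsilon_\xi(g)=|u'|-|u|$. Then $\varepsilon_\xi$ is a homomorphism from the stabiliser of $\xi$ to $\Z$, and its kernel consists of the elements which are trivial near $\xi$. In particular, elements of finite order have clopen support. We also have $\varepsilon_{\xi h}(g^h)=\varepsilon_\xi(g)$. The set $\Att(g)$ of \emph{attracting points}, the fixed points with $\varepsilon_\xi(g)>0$, is finite.

\begin{lemma}[{\cite[\S10]{Brin}, see also \cite[\S2.3]{BS}}]\label{lem:dyn}
Every $t\in V$ has a power $\tau=t^k$, with $k\ge1$, such that for each $\xi\in\supp(\tau)$ the sequence $(\xi\tau^n)_{n\ge0}$ converges to a point of $\Att(\tau)$.
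\end{lemma}

Higman's group is $\la a_i\ (i\in\Z/4\Z)\mid a_{i+1}^{a_i}=a_{i+1}^2\ra$. The elements $a_0,a_2$ generate a free subgroup of rank $2$ \cite{Higman}. We include a proof of the following known fact.

\begin{lemma}\label{lem:Higman}
Every homomorphism from Higman's group to $V$ is trivial.
\end{lemma}
\begin{proof}
Let $t\in V$ be conjugate to $t^2$, and take $\tau$ as in Lemma \ref{lem:dyn}. Then $\tau$ and $\tau^2$ are conjugate and have the same fixed points. The sum of the $\varepsilon_\xi$ over attracting points is a conjugacy invariant, and it doubles from $\tau$ to $\tau^2$. Hence $\Att(\tau)=\emptyset$ and $\tau=1$.

The image of $a_i$ therefore has finite order $n_i$, and $n_{i+1}$ divides $2^{n_i}-1$. Suppose that $n_0n_1n_2n_3>1$, and let $p$ be its smallest prime factor, say $p\mid n_{i+1}$. The order of $2$ modulo $p$ divides $n_i$ and lies strictly between $1$ and $p$, a contradiction.
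\end{proof}

\subsection{Context-free languages and actions}

Context-free languages are closed under finite unions, intersections with regular languages, homomorphisms, inverse homomorphisms, substitutions \cite{HU} and cyclic permutations \cite{Maslov}. In a finitely generated virtually free group, the words representing a given element form a context-free language \cite{MS}.

An action of a finitely generated group is \emph{context-free} if it has finitely many orbits and, for each point, the words fixing this point form a context-free language.

\begin{thm}[{\cite[Theorem A]{BDPR}, \cite[Theorem 3]{Jaspars}}]\label{thm:CFTR}
A finitely generated group has a faithful context-free action if and only if it embeds in $V$.
\end{thm}

Such groups are co-context-free by \cite{LS}, or directly by \cite[Theorem 4.11]{CFTR}.

A \emph{linear set} is a set $c+\N\Pi$ with $c\in\N^r$ and $\Pi\subset\N^r$ finite. Two disjoint sets of integers \emph{cross} if there are $i<j<i'<j'$ with $i,i'$ in one set and $j,j'$ in the other. The set $\Pi$ is \emph{stratified} if the supports of its vectors have size at most $2$ and no two of them cross.

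\begin{thm}[{Ginsburg--Spanier, see \cite[Theorem 5.4.2]{Ginsburg}}]\label{thm:GS}
If $\Lc\subseteq a_1^*\cdots a_r^*$ is context-free, then $\{v\in\N^r\mid a_1^{v_1}\cdots a_r^{v_r}\in\Lc\}$ is a finite union of linear sets $c+\N\Pi$ with $\Pi$ stratified.
\end{thm}

By Parikh's theorem, a decomposition into linear sets can moreover be computed from a grammar, see \cite[Chapter 5]{Ginsburg}.

\subsection{Wreath products}

For a group $L$ and a set $X$, the group $L\wr_X\Sym(X)$ consists of the pairs $g=(\Phi_g,\sigma_g)$, where $\Phi_g\colon X\to L$ is finitely supported and $\sigma_g\in\Sym(X)$. We write $xg$ for $x\sigma_g$. The product is given by $\sigma_{gh}=\sigma_g\sigma_h$ and $\Phi_{gh}(x)=\Phi_g(x)\,\Phi_h(xg)$.

\section{Negligible elements}\label{sec:neg}

\begin{defi}
Let $U$ be a group. A \emph{witness} for $s\in U$ is a triple $(\alpha,\beta,t)\in U^3$ with
\[ [\alpha,\beta]=s \qquad\text{and}\qquad [\alpha,\beta^{t^m}]=1 \quad\text{for all } m\in\Z\setminus\{0\}. \]
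Given $\zeta\in U$, we say that $s$ is \emph{$\zeta$-negligible} if $s$ and $\zeta$ have witnesses which commute with each other entry by entry. These elements generate a subgroup $\Neg_U(\zeta)$.
\end{defi}

In this situation, the witness for $s$ lies in the centraliser $C_U(\zeta)$. The set of $\zeta$-negligible elements is stable under conjugation by $C_U(\zeta)$, and under inversion (exchange $\alpha$ and $\beta$). So $\Neg_U(\zeta)$ is a normal subgroup of $C_U(\zeta)$. Any homomorphism $\varphi\colon U\to U'$ sends witnesses to witnesses, and induces a homomorphism
\begin{equation}\label{eq:funct}
C_U(\zeta)/\Neg_U(\zeta)\longrightarrow C_{U'}(\varphi(\zeta))/\Neg_{U'}(\varphi(\zeta)).
\end{equation}

\subsection{In Thompson's \texorpdfstring{$V$}{V}}

The next argument is a variation on the study of commuting elements in \cite{BS,Centralizers}.

\begin{prop}\label{prop:V}
For every $\zeta\in V$, the group $\Neg_V(\zeta)$ acts trivially on $\supp(\zeta)$.
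\end{prop}
\begin{proof}
Let $(\alpha,\beta,t)$ and $(\alpha',\beta',t')$ be commuting witnesses for $s$ and $\zeta$, and put $D=\la\alpha',\beta',t'\ra$. In a finite quotient of $D$, some positive power of $t'$ is trivial, hence so is $\zeta$.

Take $\tau=t^k$ as in Lemma \ref{lem:dyn}. The group $D$ commutes with $\tau$, so it permutes the finite set $\Att(\tau)$. Let $D_1\trianglelefteq D$ consist of the elements which are trivial near $\Att(\tau)$. The maps $\varepsilon_\xi$ embed a finite-index subgroup of $D/D_1$ in $\Z^{\Att(\tau)}$. Thus $D/D_1$ is residually finite, and $\zeta\in D_1$.

If $\xi\in\supp(\tau)$, it follows that $\zeta$ fixes $\xi\tau^n$ for large $n$, and therefore fixes $\xi$. In other words, $\tau$ is trivial on $\supp(\zeta)$. As $\alpha$ and $\beta$ preserve this set, $s=[\alpha,\beta]$ agrees on it with $[\alpha,\beta^\tau]=1$.
\end{proof}

\subsection{In co-context-free groups}

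This subsection is only needed for Theorem \ref{thm:B}. Let $U$ be co-context-free, and consider a map
\begin{equation}\label{eq:f}
f\colon\Z^r\to U,\qquad f(v)=g_0\,h_1^{v_1}\,g_1\cdots h_r^{v_r}\,g_r,
\end{equation}
with $g_i,h_i\in U$. The language $\{a_1^{v_1}\cdots a_r^{v_r}\mid v\in\N^r,\ f(v)\ne1\}$ is effectively context-free: pull back the co-word problem under $a_i\mapsto h_i$, $b_i\mapsto g_i$, intersect with $b_0a_1^*b_1\cdots a_r^*b_r$, and erase the $b_i$. Such languages were used in \cite{HRRT}. The last step of the next proof comes from work on stratified sets by Liu--Weiner and Brough, see \cite[\S3]{Brough}.

\begin{lemma}\label{lem:pump}
Let $W\le\Q^r$ be a subspace containing $(1,\ldots,1)$. Suppose that $f(0)\ne1$, and that $f$ is invariant under translation by $W\cap\Z^r$. Then there are linear forms $\phi_1,\ldots,\phi_q$ on $\Q^r$ such that
\begin{itemize}
\item they vanish on $W$, their supports are pairwise disjoint, and no two supports cross,
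\item every vector in $\bigcap_l\ker\phi_l$ has a positive multiple $v\in\Z^r$ with $f(v)\ne1$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a basis $w_1,\ldots,w_d$ of $W$ inside $\N^r$, and put $u_n=\sum_{i=1}^d n^iw_i$. All the $u_n$ lie in $E=\{v\in\N^r\mid f(v)\ne1\}$. By Theorem \ref{thm:GS}, infinitely many lie in one linear set $c+\N\Pi\subseteq E$ with $\Pi$ stratified, say $u_n=c+\sum_{p\in\Pi}\lambda_{n,p}\,p$. Along a subsequence, each coefficient $\lambda_{n,p}$ is either constant or tends to infinity. Let $\Pi'$ be the set of $p$ of the second kind.

The differences $u_n-u_{n'}$ along the subsequence lie in $\Q\Pi'$, and they span $W$ by the Vandermonde determinant. So $W\le\Q\Pi'$. For $v\in\Z\Pi'$ and large $n$ in the subsequence, we have $u_n+v\in E$, hence $f(v)=f(u_n+v)\ne1$.

It remains to find equations for $\Q\Pi'$. Form a graph on $\{1,\ldots,r\}$ whose edges are the two-element supports of vectors of $\Pi'$. A linear form vanishes on $\Pi'$ if and only if its restriction to each connected component does, and such a restriction is determined by any one of its coefficients. Hence $\Q\Pi'$ is the common kernel of forms supported in pairwise distinct components. Drawn as semicircles above a line, the edges meet only at their ends, so distinct components do not cross.
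\end{proof}

\begin{prop}\label{prop:coCF}
If $U$ is co-context-free and $\zeta\in U$ is an involution, then $\zeta\notin\Neg_U(\zeta)$.
\end{prop}
\begin{proof}
Suppose that $\zeta=s_1\cdots s_k$, where $s_j$ has a witness $(\alpha_j,\beta_j,t_j)$ commuting with a witness for $\zeta$. Expanding the product $\prod_j[\alpha_j,\beta_j^{t_j^m}]$ gives an identity
\begin{equation}\label{eq:expand}
g_0\,h_1^m\,g_1\cdots h_n^m\,g_n=\begin{cases}\zeta&\text{if }m=0,\\ 1&\text{if }m\ne0,\end{cases}
\end{equation}
where each $g_i$ commutes with $\zeta$ and each $h_i$ is some $t_j^{\pm1}$.

For each $i$, pick a witness $(\alpha,\beta,t)$ for $\zeta$ commuting with $h_i$. Let $X_i$ be the product of four copies of
\[ \alpha^{-1}\,T\,\beta^{-1}\,T\,\alpha\,T\,\beta\,T, \]
where each of the sixteen symbols $T$ stands for a \emph{block} $t^{x}\,h_i^{y}\,t^{-x'}h_i^{-y'}$ with four new variables. Then $f=g_0X_1g_1\cdots X_ng_n$ is a map of the form \eqref{eq:f} on $\Z^{64n}$.

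As $h_i$ commutes with $\alpha,\beta,t$, the value of $f$ only depends on the following linear forms, whose supports are pairwise disjoint:
\begin{itemize}
\item the form $\delta=x-x'$ of each block, and
\item for each $i$, the sum $\eta_i$ of the forms $y-y'$ over the blocks of $X_i$.
\end{itemize}
Let $W$ be their common kernel. At $v=0$ we have $X_i=\zeta^4=1$, so $f(0)=\zeta\ne1$. Lemma \ref{lem:pump} provides forms $\phi_l$, each a linear combination of the $\delta$'s and the $\eta_i$. We distinguish two cases.

\textbf{No $\eta_i$ occurs in any $\phi_l$.} Set one variable $y$ in each $X_i$ equal to $m\ne0$, and all other variables to $0$. This vector is in $\bigcap_l\ker\phi_l$. It gives $X_i=h_i^m$ for all $i$, so $f=1$ by \eqref{eq:expand}. Since $m$ is arbitrary, this contradicts Lemma \ref{lem:pump}.

\textbf{Some $\eta_i$ occurs in $\phi_1$, say.} All variables $y,y'$ of $X_i$ then lie in the support of $\phi_1$. In a block, $\{x,x'\}$ crosses $\{y,y'\}$, so no other $\phi_l$ involves a form $\delta$ of $X_i$. Given $m_1,m_2,m_3$, give the variables $x$ in the $j$-th copy in $X_i$ the values $-m_j,m_j,-m_j,m_j$ for $j=1,2,3$, and set all other variables to $0$. Then $X_{i'}=1$ for $i'\ne i$, and
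\[ X_i=[\alpha,\beta^{t^{m_1}}]\,[\alpha,\beta^{t^{m_2}}]\,[\alpha,\beta^{t^{m_3}}]\,\zeta. \]
This vector is in $\bigcap_l\ker\phi_l$ as soon as it is in $\ker\phi_1$, a condition of the form $c_1m_1+c_2m_2+c_3m_3=0$. There is a solution with exactly one non-zero entry if some $c_j$ vanishes, and with three non-zero entries otherwise. For every non-zero integral multiple of this solution, $X_i=\zeta$ and $f=\zeta^2=1$. Again this contradicts Lemma \ref{lem:pump}.
\end{proof}

\begin{lemma}\label{lem:re}
Given a grammar for the co-word problem of $U$ and a word representing $\zeta$, one can enumerate the words representing elements of $\Neg_U(\zeta)$.
\end{lemma}
\begin{proof}
The grammar solves the word problem, so it suffices to decide whether $[\alpha,\beta^{t^m}]=1$ for all $m\ne0$. The set of $v\in\N^4$ with $\alpha^{-1}t^{-v_1}\beta^{-1}t^{v_2}\alpha\, t^{-v_3}\beta\, t^{v_4}\ne1$ is a computable finite union of linear sets. Whether it contains some $(m,m,m,m)$ with $m\ge1$ is a question of Presburger arithmetic, hence decidable. Repeat with $t^{-1}$ in place of $t$.
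\end{proof}

\section{Detecting an involution}\label{sec:detect}

\begin{defi}
Let $L$ be a group with a finite symmetric generating set. An element $z\in L$ is \emph{detectable} if some context-free language contains every word representing $z$ and no word representing $1$.
\end{defi}

By taking inverse images, we get such a language in $\Bc^*$ for every monoid homomorphism $\Bc^*\to L$ with $\Bc$ finite. In particular, the generating set does not matter.

Let $H=\la\Sc\mid r_1,\ldots,r_m\ra$ be a finite presentation with two distinguished generators $a,b$ and no freely trivial relator. Let $\Sc'$ be a copy of $\Sc$, and use primes for copies of words. Let $F$ be the free group on $\Sc'\sqcup\{c\}$, and let $C=\la z\ra$ have order $2$. In $F\times C$, define
\[ \rho_0=[a',c]\,z,\qquad \rho_j=(r_j')^{c^{j+1}}\quad(1\le j\le m). \]
We consider the finitely presented group
\[ L(H)=\bigl\la F,\,H,\,z\ \big|\ z^2=1,\ z\text{ is central},\ \rho_j=a^{b^j}\ (0\le j\le m)\bigr\ra. \]

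\begin{prop}\label{prop:L}
The element $z\in L(H)$ has the following properties.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item If every homomorphism $H\to U$ is trivial, then every homomorphism $L(H)\to U$ kills $z$.
\item If $a,b$ generate a free subgroup of rank $2$ in $H$, then $z$ is detectable. In particular $z\ne1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Q$ be the quotient of $L(H)$ by the normal closure of $H$, that is,
\[ Q=\bigl\la \Sc',\,c,\,z\ \big|\ r_1'=\cdots=r_m'=z^2=1,\ z\text{ is central},\ [a',c]=z\bigr\ra. \]

(a) A homomorphism $L(H)\to U$ factors through $Q$. There $\la\Sc'\ra$ is a quotient of $H$, so $a'$ is killed, and with it $z=[a',c]$.

(b) The group $Q$ is the HNN extension of $H\times C$ along the automorphism $a\mapsto az$, $z\mapsto z$ of $\la a\ra\times C$. Hence $z\ne1$ in $Q$.

Add new letters $\varrho_j^{\pm1}$ to the generators of $L(H)$. Let $\theta$ be the homomorphism from words in this larger alphabet to $F\times C$ which sends the generators of $H$ to $1$, the letter $\varrho_j$ to $\rho_j$, and the other generators to themselves. The language $\theta^{-1}(z)$ is context-free, as $F\times C$ is virtually free. Erasing the letters $\varrho_j^{\pm1}$ from its words gives a context-free language $\Mc$. Observe that
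\begin{equation}\label{eq:harmless}
\text{if $\tilde w$ erases to $w$, then $w$ and $\theta(\tilde w)$ have the same image in $Q$.}
\end{equation}
So no word of $\Mc$ is trivial in $L(H)$. It remains to show that $\Mc$ contains every word $w$ representing $z$.

The subgroups $\la\Sc'\ra^{c^j}$ of $F$ generate their free product, so the images of the $\rho_j$ in $F$ freely generate a free group $R$. The elements $a^{b^j}$ also freely generate a free group. Therefore $L(H)/\la z\ra$ is an amalgamated product $F*_RH$.

\textbf{Claim.} If $f_0h_1f_1\cdots h_nf_n=1$ in $F*_RH$, with $f_i\in F$ and $h_i\in H$, then there are $c_1,\ldots,c_n\in R$ with $f_0c_1f_1\cdots c_nf_n=1$ in $F$.

We use induction on $n$, the case $n=0$ being clear. For $n\ge1$, the normal form theorem gives either some $h_i\in R$, or some $f_i\in R$ with $0<i<n$. In the first case, view $f_{i-1}h_if_i$ as one element of $F$, apply induction, and put $c_i=h_i$. In the second case, view $h_if_ih_{i+1}$ as one element of $H$. Induction replaces it by some $d\in R$, and we put $c_i=df_i^{-1}$ and $c_{i+1}=1$. This proves the claim.

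The word $w$ is trivial in $F*_RH$. By the claim, we can insert letters $\varrho_j^{\pm1}$ in $w$ to get a word $\tilde w$ with $\theta(\tilde w)\in C$. Now \eqref{eq:harmless} forces $\theta(\tilde w)=z$, so $w\in\Mc$.
\end{proof}

\section{Weighted prefix replacements}\label{sec:weights}

Let $K$ be a group with a non-empty finite symmetric generating set $\Sc$. In the spirit of the Rips construction \cite{Rips}, we write $K$ as a quotient $P/N$, where $P$ is a group of prefix replacements and $N$ has simple generators.

Let $\Sigma$ be the directed graph with vertices $v_0,v_1$ and the following edges, each carrying a \emph{weight} $\omega(e)\in K$:
\begin{itemize}
\item two loops at $v_0$, two loops at $v_1$ and one edge $v_1\to v_0$, all of weight $1$,
\item for each $s\in\Sc$, a loop at $v_0$ and an edge $v_0\to v_1$, both of weight $s$.
\end{itemize}
Let $\Omega$ be the Cantor space of infinite paths from $v_0$. A finite path $u=e_1\cdots e_n$ has weight $\omega(u)=\omega(e_n)\cdots\omega(e_1)$. If $u$ starts at $v_0$, the \emph{cone} $[u]\subseteq\Omega$ is the set of its extensions. The \emph{type} of $[u]$ is the symbol $A_{\omega(u)}$ if $u$ ends at $v_0$, and $B_{\omega(u)}$ if $u$ ends at $v_1$. Every cone contains a cone of each type, and therefore arbitrarily many disjoint ones.

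If $u,u'$ end at the same vertex, the prefix replacement $u\eta\mapsto u'\eta$ has \emph{degree} $\omega(u)^{-1}\omega(u')$. It has degree $1$ exactly when $[u]$ and $[u']$ have the same type. A \emph{map of degree $k$} is a bijection between clopen sets made of finitely many prefix replacements, all of degree $k$. Restriction to a smaller cone does not change the degree, and degrees multiply under composition. So the maps $\Omega\to\Omega$ which have a degree form a group $P$, with a homomorphism $\deg\colon P\to K$. Let $N$ be its kernel.

To \emph{subdivide} $[u]$ is to replace it by the cones $[ue]$, where $e$ is an edge. Record the types of a finite family of cones as an element of the free abelian group $\mathcal T$ on the set of types. Subdividing a cone of type $\tau$ then adds an element $\partial\tau$, namely
\[ \partial B_k=A_k+B_k,\qquad \partial A_k=A_k+\sum_{s\in\Sc}\partial B_{sk}. \]
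The family of all $A_k$ and $\partial B_k$ is a basis of $\mathcal T$. By the second formula,
\begin{equation}\label{eq:basis}
\text{the elements $\partial\tau$ form a basis of $\mathcal T$.}
\end{equation}
The graph $\Sigma$ was chosen for this property. The next two lemmas are what the homology theory of graph groupoids \cite{Matui,NO} predicts from it, and we give direct proofs.

\begin{lemma}\label{lem:maps}
For all non-empty clopen sets $O,O'\subseteq\Omega$ and all $k\in K$, there is a map $O\to O'$ of degree $k$. In particular, $\deg\colon P\to K$ is surjective.
\end{lemma}
\begin{proof}
Call $\mu\in\mathcal T$ \emph{positive} if it is non-zero with non-negative coefficients. It is then the type of a family of disjoint cones, whose union is unique up to maps of degree $1$. Write $\mu\sim\nu$ if the unions for $\mu$ and $\nu$ are related by a map of degree $1$. This equivalence relation is compatible with addition.

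If $\tau$ occurs in $\mu$, subdividing gives $\mu\sim\mu+\partial\tau$. For any positive $\mu$, repeated subdivision yields some $\mu'\sim\mu$ in which $\tau$ occurs, so that $\mu+\partial\tau\sim\mu'+\partial\tau\sim\mu'\sim\mu$. By \eqref{eq:basis}, any two positive elements become equal after adding suitable elements $\partial\tau$ to each. They are therefore equivalent, which is the case $k=1$.

In general, take cones $[u]$ and $[u']$ of types $A_1$ and $A_k$, and compose $O\to[u]\to[u']\to O'$.
\end{proof}

A \emph{swap} is an element of $N$ which exchanges two disjoint cones of the same type by prefix replacement and fixes all other points. Its support is never the whole of $\Omega$, since more than two edges leave $v_0$.

\begin{lemma}\label{lem:swaps}
The group $N$ is generated by swaps.
\end{lemma}
\begin{proof}
Let $N_0$ be the subgroup generated by swaps. For partitions of $\Omega$ into cones, write $\Pc\approx\Pc'$ if some element of $N_0$ maps each cone of $\Pc$ onto a cone of $\Pc'$ by prefix replacement. Type-preserving permutations of a partition are products of swaps. So if $\Pc\approx\Pc'$, then
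\begin{enumerate}[label=(\arabic*)]
\item every type-preserving bijection $\Pc\to\Pc'$ is induced by an element of $N_0$, and
\item subdividing one cone in each partition, both of the same type, gives equivalent partitions.
\end{enumerate}

Let $g\in N\setminus\{1\}$. It maps some cone $O$ to a disjoint cone by prefix replacement. After multiplying by a swap, we may assume that $g$ is trivial on $O$. Choose partitions $\Pc,\Pc'$ containing $O$ such that $g$ is induced by a type-preserving bijection $\Pc\to\Pc'$. Both arise from the coarsest partition $\Pc_0$ containing $O$ by successive subdivisions outside $O$. They have the same types with the same multiplicities, so by \eqref{eq:basis} the two sequences of subdivisions involve the same types $\tau_1,\ldots,\tau_n$, up to order.

Choose a partition of $O$ which includes distinct cones $O_1,\ldots,O_n$ of types $\tau_1,\ldots,\tau_n$, and substitute it for $O$ in $\Pc_0$, $\Pc$ and $\Pc'$. Let $\Pc''$ be obtained from the new $\Pc_0$ by subdividing $O_1,\ldots,O_n$. Applying (2) $n$ times gives $\Pc\approx\Pc''$, and likewise $\Pc'\approx\Pc''$. By (1), we conclude that $g\in N_0$.
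\end{proof}

\begin{lemma}\label{lem:witness}
Let $E\subsetneq O$ be non-empty clopen subsets of $\Omega$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item There is $t\in N$, supported in $O$, such that $Et^m\cap E=\emptyset$ for all $m\ne0$.
\item A swap $s$ with support $E$ has a witness in $N$ whose entries are supported in $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Split $O\setminus E$ into non-empty clopen sets $O_-$ and $O_+$. By Lemma \ref{lem:maps}, we can let $t$ map $O_-$ onto $O_-\sqcup E$, and $E\sqcup O_+$ onto $O_+$. Then $Et^m\subseteq O_+$ for $m\ge1$.

(b) Split one of the cones exchanged by $s$ into non-empty clopen sets $E_1,E_2$, and put $E_3=E_1s$ and $E_4=E_2s$. Identify these four sets using $s$ and a map $E_1\to E_2$ of degree $1$. This gives a copy of $\Sym(4)$ in $N$, supported in $E$, in which $s=(1\,3)(2\,4)$. Take $\alpha=(1\,3)$, $\beta=(1\,2)(3\,4)$ and $t$ as in (a). Then $[\alpha,\beta]=s$, while $\alpha$ and $\beta^{t^m}$ have disjoint supports for $m\ne0$.
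\end{proof}

\section{Building co-context-free groups}\label{sec:groups}

In this section we prove Theorem \ref{thm:C}. Fix a finitely presented group $L$ with a detectable central involution $z$. We apply Section \ref{sec:weights} to $K=L/\la z\ra$, and write $\bar\lambda\in K$ for the image of $\lambda\in L$.

\subsection{The construction}

Let $e,e'$ be the two loops at $v_0$ from the first item in the definition of $\Sigma$, and let $X_0\subset\Omega$ be the set of paths $ue^\infty$. The \emph{code} of such a point is the shortest possible $u$, and its weight is $\omega(u)$. The group $P$ preserves $X_0$, and $\omega(xp)=\omega(x)\deg(p)$. We add two points of weight $1$ and put $X=X_0\sqcup\{*_1,*_2\}$.

Let $\mathbb G\le L\wr_X\Sym(X)$ be generated by the following \emph{basic elements}.
\begin{enumerate}[label=(\roman*)]
\item For $p\in P$ and $\lambda\in L$ with $\deg(p)=\bar\lambda$, the element $g_{p,\lambda}$. It acts as $p$ on $X_0$ and fixes $*_1,*_2$. Its function $\Phi$ equals $\lambda$ at $*_1$ and $*_2$, and $1$ on $X_0$.
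\item The transpositions $(x\ y)$ of two points of weight $1$, with $\Phi=1$.
\item The element $z_1$, which acts trivially on $X$, with $\Phi(*_1)=z$ and $\Phi=1$ elsewhere.
\end{enumerate}
We have $g_{p,\lambda}\,g_{p',\lambda'}=g_{pp',\lambda\lambda'}$, and we identify $n\in N$ with $g_{n,1}$. The involution
\[ \zeta=g_{1,z} \]
commutes with all the $g_{p,\lambda}$.

\begin{lemma}\label{lem:degree}
There is a homomorphism $\deg\colon\mathbb G\to K$ such that
\begin{equation}\label{eq:degree}
\overline{\Phi_g(x)}\;\omega(xg)=\omega(x)\deg(g)\qquad\text{for all }g\in\mathbb G,\ x\in X.
\end{equation}
If $g\in\mathbb G$ acts trivially on $X$, then $\Phi_g$ takes its values in $\{1,z\}$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:degree} determines $\deg(g)$. It holds for $g_{p,\lambda}$ with degree $\deg(p)$, and for the other basic elements with degree $1$. It passes to products, with the degrees multiplying, and basic elements are closed under inversion. If $g$ acts trivially on $X$, a point with $\Phi_g(x)=1$ shows that $\deg(g)=1$. Then $\overline{\Phi_g(x)}=1$ for every $x$.
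\end{proof}

\begin{lemma}\label{lem:neg}
Every swap $s\in N$ is $\zeta$-negligible in $\mathbb G$.
\end{lemma}
\begin{proof}
Split $\Omega$ into non-empty clopen sets $O,O'$ with $\supp(s)\subsetneq O$, and choose a cone $[u]\subsetneq O'$ of type $A_1$. Lemma \ref{lem:witness} gives a witness $(\alpha,\beta,t)$ for $s$ supported in $O$. It also gives $t_0\in N$, supported in $O'$, with $[u]t_0^m\cap[u]=\emptyset$ for $m\ne0$. The points $y_1=ue^\infty$ and $y_2=ue'e^\infty$ lie in $[u]$ and have weight $1$. Put
\[ \alpha'=z_1,\qquad \beta'=(*_1\ *_2),\qquad t'=t_0^{(*_1\ y_1)(*_2\ y_2)}. \]
Then $[\alpha',\beta']=\zeta$. For $m\ne0$, the conjugate of $\beta'$ by $(t')^m$ is the transposition of the points $y_1t_0^m$ and $y_2t_0^m$ of $X_0$, so it commutes with $\alpha'$. Thus $(\alpha',\beta',t')$ is a witness for $\zeta$. Its permutations and functions are supported in $(O'\cap X_0)\cup\{*_1,*_2\}$, so it commutes with $(\alpha,\beta,t)$.
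\end{proof}

Fix a finite presentation of $L$ with $z$ among the generators. For each generator $\lambda$, choose an element $\hat\lambda=g_{p,\lambda}$ using Lemma \ref{lem:maps}, with $\hat z=\zeta$. Each relator, evaluated at the $\hat\lambda$, gives an element of $N$. Write it as a product of swaps using Lemma \ref{lem:swaps}.

Next, for each path $u$ of length $2$ from $v_0$, choose a path $u'$ of length $1$ with the same ends. By Lemma \ref{lem:maps} applied to the complements of $[u]$ and $[u']$, the map $u\eta\mapsto u'\eta$ extends to some $p_u\in P$.

We define $G\le\mathbb G$ as the subgroup generated by the following finite list of basic elements:
\begin{itemize}
\item the elements $\hat\lambda$,
\item those used in the proof of Lemma \ref{lem:neg} for the finitely many swaps above, and
\item one element of the form $g_{p_u,\lambda}$ for each $u$.
\end{itemize}
The $\hat\lambda$ centralise $\zeta$, and the relators evaluate to elements of $\Neg_G(\zeta)$. So $\lambda\mapsto\hat\lambda$ induces the homomorphism $L\to C_G(\zeta)/\Neg_G(\zeta)$ required by Theorem \ref{thm:C}. Moreover, $G$ has finitely many orbits on $X$, because every code of length greater than $2$ is shortened by some $p_u$.

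\subsection{The co-word problem}

Let $\Ac$ be a finite symmetric generating set of $G$ made of basic elements. Let $Y$ be the finite set consisting of $*_1$, $*_2$ and the points whose code has length at most $\ell$. For $\ell$ large enough, the following holds.

\begin{quote}
If $a\in\Ac$ and $x\notin Y$ has code $uv$ with $|u|=\ell$, then $\Phi_a(x)=1$ and $xa$ has code $u'v$, where $u'$ only depends on $a$ and $u$.
\end{quote}

A pushdown automaton can therefore follow a point of $X$ while reading a word over $\Ac$. It stores the code on its stack, first letter on top, using two additional symbols for $*_1$ and $*_2$. By looking at the top $\ell+1$ symbols, it can tell whether the current point lies in $Y$, and it can apply any generator. We draw two conclusions.
\begin{itemize}
\item The action of $G$ on $X$ is context-free. By Theorem \ref{thm:CFTR}, the image $\bar G$ of $G$ in $\Sym(X)$ embeds in $V$. By Lemma \ref{lem:degree}, the kernel of $G\to\bar G$ is an elementary abelian $2$-group.
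\item For $x,y\in Y$ and $a\in\Ac$, let $\Lc_{x,a,y}$ be the set of words which start with $a$ and lead from $x$ to $y$ with no intermediate visit to $Y$. This language is context-free.
\end{itemize}

The next proof combines the ideas used for wreath products in \cite{HRRT} with the cyclic permutations of \cite{LS}. The difference is that the automaton never solves the word problem of $L$.

\begin{prop}\label{prop:GcoCF}
The group $G$ is co-context-free.
\end{prop}
\begin{proof}
Let $\Bc=Y\times\Ac\times Y$, and map $\Bc^*$ to $L$ by $(x,a,y)\mapsto\Phi_a(x)$. As $z$ is detectable, some context-free language $\Mc\subseteq\Bc^*$ contains all words with image $z$ and none with image $1$. Intersect $\Mc$ with the regular language of words
\[ (x_0,a_1,x_1)(x_1,a_2,x_2)\cdots(x_{n-1},a_n,x_n),\qquad n\ge1, \]
substitute $\Lc_{x,a,y}$ for each letter $(x,a,y)$, and close under cyclic permutations. This gives a context-free language $\Lc\subseteq\Ac^*$.

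If $w$ arises by substitution from the displayed word, then $\Phi_w(x_0)=\Phi_{a_1}(x_0)\cdots\Phi_{a_n}(x_{n-1})$, since the $\Phi_a$ are trivial outside $Y$. This product is not $1$. Hence every word of $\Lc$ is non-trivial in $G$.

Conversely, let $w$ be non-trivial in $G$ but trivial in $\bar G$. By Lemma \ref{lem:degree}, there is a point $x$ with $\Phi_w(x)=z$. The path labelled $w$ from $x$ is closed, and it must meet $Y$. So we can write $w=w_1w_2$ with $x_0=xw_1\in Y$. The element $\Phi_{w_2w_1}(x_0)$ is conjugate to $\Phi_w(x)$, hence equal to $z$. Cutting the closed path labelled $w_2w_1$ from $x_0$ at its visits to $Y$ gives a word of $\Bc^*$ with image $z$. This word lies in $\Mc$, and so $w\in\Lc$.

The co-word problem of $G$ is thus the union of $\Lc$ with the co-word problem of $\bar G$. Both are context-free.
\end{proof}

\subsection{A central extension inside \texorpdfstring{$V$}{V}}

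The following proposition completes the proof of Theorem \ref{thm:C}.

\begin{prop}
The group $\hat G=\{(g,\lambda)\in G\times L\mid\deg(g)=\bar\lambda\}$ embeds in $V$. It is a central extension of $G$ by the subgroup $\la(1,z)\ra$ of order $2$.
\end{prop}
\begin{proof}
The second statement is clear, and shows that $\hat G$ is finitely generated. By \eqref{eq:degree}, the group $\hat G$ acts on $\hat X=\{(x,\mu)\in X\times L\mid\bar\mu=\omega(x)\}$ via
\[ (x,\mu)\cdot(g,\lambda)=\bigl(xg,\ \Phi_g(x)^{-1}\mu\lambda\bigr). \]
There are finitely many orbits, since $\hat X\to X$ is two-to-one. If $(g,\lambda)$ acts trivially, then $g$ fixes $X$ pointwise. A point with $\Phi_g(x)=1$ gives $\lambda=1$, and then $\Phi_g=1$. So the action is faithful.

Lift the weights of the edges to $L$, with $e$ lifted to $1$. This lifts $\omega$ to a map $\hat\omega\colon X\to L$, where we set $\hat\omega(*_1)=\hat\omega(*_2)=1$. The points of $\hat X$ are the pairs $(x,\hat\omega(x)z^i)$ with $i\in\Z/2\Z$. Suppose that $x\notin Y$ has code $uv$ with $|u|=\ell$, and that $xa$ has code $u'v$. The generator $(a,\lambda)$ then multiplies $z^i$ by $\hat\omega(u')^{-1}\hat\omega(u)\lambda\in\{1,z\}$, which does not depend on $v$. The automaton of the previous subsection can thus keep track of $i$ in its state. The action is context-free, and Theorem \ref{thm:CFTR} applies.
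\end{proof}

\section{No universal group}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $H$ be Higman's group, with $a=a_0$ and $b=a_2$. By Proposition \ref{prop:L}(b), the central involution $z\in L(H)$ is detectable. Let $G$ and $\zeta$ be given by Theorem \ref{thm:C}. It only remains to show that every homomorphism $\varphi\colon G\to V$ kills $\zeta$.

Put $\zeta'=\varphi(\zeta)$. Its support is clopen and invariant under $C_V(\zeta')$. Restricting to this support and extending by the identity defines a homomorphism $C_V(\zeta')\to V$. It sends $\zeta'$ to itself, and it kills $\Neg_V(\zeta')$ by Proposition \ref{prop:V}. Using \eqref{eq:funct}, we obtain a homomorphism
\[ L(H)\longrightarrow C_G(\zeta)/\Neg_G(\zeta)\longrightarrow C_V(\zeta')/\Neg_V(\zeta')\longrightarrow V \]
sending $z$ to $\zeta'$. By Lemma \ref{lem:Higman} and Proposition \ref{prop:L}(a), we have $\zeta'=1$.
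\end{proof}

For Theorem \ref{thm:B}, we adapt the classical proof that there is no universal finitely presented group with solvable word problem, see \cite{Miller}. We need the Adian--Rabin construction, in the form of \cite[Lemma 3.6]{Miller}. Given a finite presentation of a group $\Gamma$ and a word $w$ in its generators, one can compute a finite presentation $H_w$, whose generators include those of $\Gamma$, such that
\begin{itemize}
\item if $w\ne1$ in $\Gamma$, the inclusion of generators embeds $\Gamma$ in $H_w$, and
\item if $w=1$ in $\Gamma$, the group $H_w$ is trivial.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The first statement is the case of a constant sequence. Suppose that every co-context-free group embeds in some $U_i$. Let $\Gamma$ be the free product of a finitely presented group with unsolvable word problem and the free group on $a,b$. From a word $w$ we can compute a finite presentation of $L_w=L(H_w)$. Consider the following statement.
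\begin{quote}
$(\star_w)$\quad There exist $i$, an involution $\zeta\in U_i$, and a homomorphism from $L_w$ to $C_{U_i}(\zeta)/\Neg_{U_i}(\zeta)$ which sends $z$ to the class of $\zeta$.
\end{quote}

If $w\ne1$ in $\Gamma$, then $z\in L_w$ is detectable by Proposition \ref{prop:L}(b). The group given by Theorem \ref{thm:C} embeds in some $U_i$, so $(\star_w)$ holds by \eqref{eq:funct}.

If $w=1$ in $\Gamma$, then $H_w$ is trivial, and Proposition \ref{prop:L}(a) with $U=L_w$ gives $z=1$. In this case $(\star_w)$ would imply $\zeta\in\Neg_{U_i}(\zeta)$, so it fails by Proposition \ref{prop:coCF}.

Finally, the set of words $w$ satisfying $(\star_w)$ is recursively enumerable. Indeed, we search over all $i$ and all assignments of words of $U_i$ to the generators of $L_w$. Using the grammar, we check that the image $\zeta$ of $z$ is an involution commuting with the other images. Using Lemma \ref{lem:re}, we wait for all the relators to appear in $\Neg_{U_i}(\zeta)$.

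Hence the non-trivial words of $\Gamma$ are recursively enumerable. So are the trivial ones, and $\Gamma$ has solvable word problem, a contradiction.
\end{proof}

Our construction depends on a central element of finite order, and on infinitely many commutation relations between finitary permutations. This leaves two restricted forms of Lehnert's conjecture open.

\begin{ques}
Does every torsion-free co-context-free group embed in $V$? Does every finitely presented one?
\end{ques}

The groups of Theorem \ref{thm:C} also differ from subgroups of $V$ only by a locally finite kernel, so Theorem \ref{thm:B} is compatible with a positive answer to the next question.

\begin{ques}
Does every co-context-free group have a locally finite normal subgroup whose quotient embeds in $V$?
\end{ques}

\end{document}
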